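\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Reflection of Singular Stochastic Partial Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}: We prove global existence and uniqueness for scalar singular
stochastic partial differential equations (SPDEs) reflected in the unit ball of the
space of continuous functions or, more generally, between two continuous walls. The
result is pathwise, it holds in the full subcritical regime, and the reflection needs
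no new counterterms. It applies, for instance, to the two-dimensional generalised
parabolic Anderson model. For space-time white noise it gives a Wong--Zakai theorem and
a stochastic flow for the reflected stochastic heat equation.

\section{Introduction}

Let $\T=(\R/\Z)^d$ and $E=C(\T)$. Given $T>0$ and two continuous functions
$\psi_-<\psi_+$ on $[0,T]\times\T$, called the walls, put
\[
K_t=\{v\in E:\ \psi_-(t)\le v\le\psi_+(t)\}.
\]
For $\psi_\pm=\pm1$ this is the closed unit ball of $E$. We look for a function $u$ with
$u(t)\in K_t$ and a measure $\eta$, acting only where $u$ touches a wall, such that
\begin{equation}\label{eq-main}
\partial_tu=\Delta u+f_0(u)+\sum_{i=1}^mf_i(u)\,\xi_i+\eta,\qquad u(0)=u_0\in K_0.
\end{equation}
The functions $f_i:\R\to\R$ are smooth. The noises $\xi_i$ are distributions of
parabolic H\"older regularity $\beta>-2$, which is the whole subcritical range. They
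need not be white in time, and they may be independent of time.

If $\beta\le-1$, the products $f_i(u)\xi_i$ have no classical meaning and must be
renormalised. In the absence of $\eta$ this is done by the theory of regularity
structures \cite{Hai,BHZ,BCCH}; see also \cite{GIP}. The outcome is a local flow:
$S_{s,t}(v)$ is the value at time $t$ of the unreflected solution started from $v\in E$
at time $s$. We use this flow to give a meaning to \eqref{eq-main}. Let
$P_t=e^{t\Delta}$, let $p_t$ be its kernel, and put
\[
G_{s,t}\eta(x)=\int_{[s,t)\times\T}p_{t-r}(x-y)\,\eta(dr,dy).
\]

\begin{definition}\label{def-sol}
We call $(u,\eta)$ a solution of Problem \eqref{eq-main} if
\begin{enumerate}
\item[(i)] $u\in C([0,T];E)$, $u(0)=u_0$ and $u(t)\in K_t$ for all $t$;
\item[(ii)] $\eta$ is a finite signed measure on $[0,T]\times\T$ and
$|\eta|(\{t\}\times\T)=0$ for all $t$;
\item[(iii)] as the mesh of a partition $(t_i)$ of $[0,T]$ tends to zero,
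\[
\sum_i\bigl\|u(t_{i+1})-S_{t_i,t_{i+1}}(u(t_i))-G_{t_i,t_{i+1}}\eta\bigr\|_{L^1(\T)}\to0;
\]
\item[(iv)] $\int(\phi-u)\,d\eta\ge0$ for every $\phi\in C([0,T];E)$ with
$\phi(t)\in K_t$ for all $t$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem-def}
Condition (iv) holds if and only if $\eta^+$ is carried by $\{u=\psi_-\}$ and $\eta^-$
by $\{u=\psi_+\}$, as one sees by taking for $\phi$ local perturbations of $u$.
Condition (iii) is modelled on Davie's formulation of rough differential equations
\cite{Davie}, which was used for reflected equations in \cite{DGHT}. For space-time
white noise it gives the usual It\^o solution, see Theorem \ref{thm-WZ}.
\end{remark}

Reflected heat equations with space-time white noise were introduced by Nualart and
Pardoux \cite{NP}, whose noise is additive. For multiplicative noise, existence is due to
Donati-Martin and Pardoux \cite{DP} and uniqueness to Xu and Zhang \cite{XZ}; two walls
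are treated in \cite{ZY}. Such equations describe interfaces near a hard wall \cite{FO}.
Brze\'zniak and Zhang \cite{BZ} constructed the reflection in the unit ball of a Hilbert
space for a class of evolution equations containing the two-dimensional Navier--Stokes
equations, and Li, Li and Zhang \cite{LLZ} treated fully local monotone coefficients. In
all these works the noise is additive or is integrated in the sense of It\^o.

Much less is known without It\^o's integral. For ordinary differential equations driven by
a rough path, Aida \cite{Aida} proved the existence of reflected solutions. Deya,
Gubinelli, Hofmanov\'a and Tindel \cite{DGHT} proved uniqueness on the half-line, and
penalisation was studied in \cite{RTT}. Gassiat \cite{Gas} showed that uniqueness can
fail for systems. Obstacle problems for parabolic equations driven by a
finite-dimensional rough path appear in \cite{LZZ}. We know of no earlier solution theory
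that combines reflection with the renormalisation of singular SPDEs. In particular, the
existence of solutions of \eqref{eq-main} for spatial white noise in dimension two
appears to be new, as does a reflected version of the Wong--Zakai theorem of Hairer and
Pardoux \cite{HP}.

Our aim is to show that \eqref{eq-main} is globally well posed whenever regularity
structures solve the equation without reflection. We assume only that the renormalised
models converge, and we prove the following in Theorems \ref{thm-sing} and \ref{thm-WZ}.
\begin{itemize}
\item Problem \eqref{eq-main} has exactly one solution on $[0,T]$. No growth or
non-degeneracy condition is imposed on the $f_i$. If they are bounded together with
their derivatives, a single wall is also allowed.
\item The solution is the limit of the penalised equations with smooth noise and with
the counterterms of the unreflected equation. The two approximations may be removed
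at any relative speed.
\item The solution is locally Lipschitz in the initial value and the walls, and locally
H\"older in the model.
\item For space-time white noise it is the It\^o solution.
\end{itemize}
Our equations are scalar, so these results do not contain those of \cite{BZ} on the
Navier--Stokes system. The example in \cite{Gas} shows that a pathwise statement of this
generality cannot be expected for systems.

The difficulty is that $\eta$ is only a measure. Its convolution with the heat kernel
does not have the local expansion that regularity structures need in order to define
$f_i(u)\xi_i$. We avoid this product by transporting $\eta$ with the derivative of the
unreflected flow, through the formula of Alekseev and Gr\"obner \cite{Alek}. This calls
for pointwise bounds on the kernel of that derivative and on its dependence on the
solution, uniformly in the regularisation. We show that such bounds follow from short-time
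estimates in the supremum norm and the maximum principle alone.

The treatment of the penalised equations follows the plan of \cite{BZ}. An interior point
of the domain bounds the variation of the penalty, an idea going back to Tanaka
\cite{Tan}; the distance to the domain is then shown to vanish uniformly; finally the
approximations are shown to be Cauchy. For the last step It\^o's formula is not
available. We adapt instead the comparison argument of \cite{NP}, in which a solution is
shifted by a constant. Here we shift its initial value and keep its reflection term
fixed.

Section \ref{sec-frame} lists the properties of the unreflected flow that we use. The
kernel bounds are proved in Section \ref{sec-kernel}, and the penalised equations are
studied in Section \ref{sec-pen}. Section \ref{sec-main} contains the abstract result,
Theorem \ref{thm-main}. Regularity structures enter only in Section \ref{sec-sing}, where
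it is applied to singular SPDEs.

\section{Framework}\label{sec-frame}

We write $\|\cdot\|$ for the norm of $E$, $B_R$ for its closed ball of radius $R$, and
$\|u\|_T=\sup_{t\le T}\|u(t)\|$. The distance on $\T$ is $|x-y|$, its closed balls are
$B(x,\ell)$, and $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(\T)$. The letter $D$
denotes the Fr\'echet derivative in $E$.

By a \emph{regular equation} with \emph{force} $h\in C([0,T]\times\T)$ we mean
\begin{equation}\label{eq-reg}
\partial_tu=\Delta u+F(t,x,u,\nabla u)+h,\qquad
F(t,x,u,\nabla u)=F_0(t,x,u)+F_1(t,x,u)\cdot\nabla u,
\end{equation}
with smooth $F_0,F_1$. We use three classical facts; see \cite{LSU} for the parabolic
theory. In them, $S$ is the flow of \eqref{eq-reg} with $h=0$.

\begin{trivlist}
\item[\textbf{(R.1)}] For $u(s)\in E$ there is a unique mild solution, which persists
as long as it stays bounded. It is locally in $W^{2,1}_p$, $p<\infty$, for $t>s$, and
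$\|\nabla u(t)\|=O((t-s)^{-1/2})$. This remains true if $h$ also depends on $u$ in a
Lipschitz way. The map $v\mapsto S_{s,t}(v)$ is smooth and its derivative solves the
linearised equation.
\item[\textbf{(R.2)}] Let $u,u'$ be solutions with forces $h,h'$. If $u'(s)\le u(s)$ and
$h'\le h$ on $\{u'>u\}$, then $u'\le u$. (Test the linear equation for $u'-u$ with
$(u'-u)^+$ and use Gronwall's lemma.)
\item[\textbf{(R.3)}] If $S_{r,t}(u(r))$ exists for all $r\in[s,t]$, then
\[
u(t)=S_{s,t}(u(s))+\int_s^tDS_{r,t}(u(r))\,h(r)\,dr.
\]
(Differentiate $r\mapsto S_{r,t}(u(r))$, using
$u(r+\delta)-S_{r,r+\delta}(u(r))=\delta h(r)+o(\delta)$.)
\end{trivlist}

Let $\ep$ run through a sequence tending to zero. Consider regular equations with
nonlinearities $F^\ep$ and flows $S^\ep$, and put
$Q^\ep_{s,t}(v)=S^\ep_{s,t}(v)-P_{t-s}v$. No uniform bound on $F^\ep$ is assumed. We fix
$R>2$ and make the following assumptions.

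\begin{trivlist}
\item[\textbf{(A.1)}] There are $\kappa\in(0,\frac12)$, $N>0$ and $\tau_0\in(0,1]$ such
that, for all $\ep$, all $v\in B_{R+2}$ and all $0\le s\le t\le T$ with $t-s\le\tau_0$,
the solution $S^\ep_{s,t}(v)$ exists and
\[
\|D^jQ^\ep_{s,t}(v)\|\le N(t-s)^\kappa,\qquad j=0,1,2,3.
\]
Decreasing $\tau_0$, we suppose that $N\tau_0^\kappa\le1$.
\item[\textbf{(A.2)}] There are maps $S_{s,t}:B_{R+2}\to E$ such that
$\rho_\ep:=\rho(S^\ep,S)\to0$, where $\rho(S,S')$ is the supremum of
$\|S_{s,t}(v)-S'_{s,t}(v)\|$ over the $s,t,v$ in (A.1).
\item[\textbf{(A.3)}] The walls are continuous, $\psi_-<\psi_+$, $|\psi_\pm|\le R-2$,
and $u_0\in K_0$.
\end{trivlist}

Definition \ref{def-sol} is understood with the maps $S$ of (A.2). We also write $S^0=S$
and $Q^0_{s,t}=S_{s,t}-P_{t-s}$. By uniform convergence, $S$ is jointly continuous,
$S_{r,t}\circ S_{s,r}=S_{s,t}$ on $B_R$, and $Q^0_{s,t}$ is bounded and Lipschitz with
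constant $N(t-s)^\kappa$. The constants $c,C>0$ may depend on $d,T,R,\kappa,N,\tau_0$ and
the walls, but not on $\ep$, on $u_0$ or on the penalisation parameter $n$.

Kernels will be measured by the weight
$\omega_\tau(x)=\tau^{1/2}(\tau^{1/2}+|x|)^{-d-1}$. It is comparable to the Poisson
kernel of $\T$ at time $\tau^{1/2}$. Hence, for $\sigma,\tau\in(0,1]$,
\begin{equation}\label{eq-omega}
p_\tau\le C\omega_\tau,\qquad \omega_\tau\ge c\tau^{1/2},\qquad
\int_\T\omega_\tau\le C,\qquad \omega_\sigma*\omega_\tau\le C\omega_{\sigma+\tau}.
\end{equation}
For a measure on $[0,T]\times\T$, extended by zero to all times, put
\[
\|\eta\|_*=\sup\bigl\{\ell^{-d}\,|\eta|\bigl([s,s+\ell^2]\times B(x,\ell)\bigr):\
s\in\R,\ x\in\T,\ 0<\ell\le1\bigr\}.
\]
We identify a function $h$ with the measure $h\,dt\,dx$.

\begin{lemma}\label{lem-morrey}
Let $\alpha>0$ and $0<t-s\le1$. Then
\begin{equation}\label{eq-morrey1}
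\int_{[s,t)\times\T}(t-r)^\alpha\omega_{t-r}(x-y)\,|\eta|(dr,dy)
\le C_\alpha(t-s)^\alpha\|\eta\|_*,
\end{equation}
and, for every bounded function $h$,
\begin{equation}\label{eq-morrey2}
\|h1_{[s,t]}\|_*\le C\sup_{s\le r\le t}\bigl\|G_{s,r}|h|\bigr\|.
\end{equation}
\end{lemma}

\begin{proof}
Cover $\T$ by a grid of balls of radius $\sigma^{1/2}$. The region $\sigma/2<t-r\le\sigma$
contributes at most $C\sigma^\alpha\|\eta\|_*\sum_{k\in\Z^d}(1+|k|)^{-d-1}$ to the
integral. Summing over $\sigma=2^{-j}(t-s)$ gives \eqref{eq-morrey1}. For
\eqref{eq-morrey2}, set $h=0$ outside $[s,t]$. Since $P$ is a contraction, the supremum
on the right also bounds $G_{s,r}|h|$ for $r>t$. It remains to observe that
$p_{r_0+2\ell^2-r}(x-y)\ge c\ell^{-d}$ for $(r,y)\in[r_0,r_0+\ell^2]\times B(x,\ell)$.
\end{proof}

\section{The kernel of the linearised equation}\label{sec-kernel}

Assumption (A.1) says that $DS^\ep_{s,t}(v)$ is close to $P_{t-s}$ as an operator on $E$.
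In this section we turn this into a pointwise statement about kernels. We first show that
the linearised equation carries almost nothing far beyond the parabolic distance.

\begin{lemma}\label{lem-local}
Let $\gamma\in(0,\frac12)$, $A>0$, $v\in B_{R+2}$ and $0<\sigma=t-s\le\tau_0$. If
$g\in E$ vanishes on $B(x_0,\sigma^{1/2-\gamma})$, then
\[
|DS^\ep_{s,t}(v)g\,(x_0)|\le C_{\gamma,A}\,\sigma^A\|g\|.
\]
\end{lemma}

\begin{proof}
We may assume that $\|g\|\le1$ and, by continuity, that $v$ is smooth. The function
$w(r)=DS^\ep_{s,r}(v)g$ is bounded by $2$, so only small $\sigma$ need be considered. It
solves an equation
\begin{equation}\label{eq-lin}
\partial_rw=\Delta w+b\cdot\nabla w+Vw
\end{equation}
with smooth coefficients. The weak maximum principle holds for \eqref{eq-lin} whatever
the size of $b$ and $V$.

Fix an integer $L\ge A/(\kappa\wedge\gamma)$ and put $\ell=\sigma^{1/2-\gamma}/L$. For
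$x_1\in\T$ let $\phi=\min(1,|\cdot-x_1|/\ell)$ and $\Phi(r)=DS^\ep_{s,r}(v)\phi$. Then
$\Phi$ is a nonnegative solution of \eqref{eq-lin}. By (A.1), for $r\in[s,t]$,
\[
\|\Phi(r)-\phi\|\le N\sigma^\kappa+\|P_{r-s}\phi-\phi\|
\le N\sigma^\kappa+CL\sigma^\gamma=:\delta.
\]
We take $\sigma$ so small that $\delta\le\frac12$ and $L\ell<\frac12$.

Let $m_i$ be the maximum of $|w|$ on $[s,t]\times B(x_0,i\ell)$. Take $0\le i<L$ and
$x_1\in B(x_0,i\ell)$. On the base of the cylinder $[s,t]\times B(x_1,\ell)$ we have
$w=0$. On its lateral boundary $|w|\le m_{i+1}$ and $\Phi\ge\frac12$. Hence
$|w|\le2m_{i+1}\Phi$ in the cylinder. Since $\Phi(r,x_1)\le\delta$, we obtain
$m_i\le2\delta m_{i+1}$. Therefore $m_0\le2(2\delta)^L\le C_{\gamma,A}\sigma^A$.
\end{proof}

From now on $\alpha=\kappa/4$. For $0<\sigma=t-s\le\tau_0$ define
\[
e^\ep_{s,t}(v;x,y)=\bigl[DQ^\ep_{s,t}(v)\,p_\sigma(\cdot-y)\bigr](x).
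\]

\begin{lemma}\label{lem-step}
There is $\nu=\nu(d,\kappa)\in(0,1)$ such that, for $v\in B_{R+1}$ and $\|z\|\le1$,
\begin{align}
|e^\ep_{s,t}(v;x,y)|+|De^\ep_{s,t}(v;x,y)z|&\le C\sigma^{2\alpha}\omega_\sigma(x-y),
\label{eq-step1}\\
|e^\ep_{s,t}(v;x,y)-e^{\ep'}_{s,t}(v;x,y)|
&\le C\rho(S^\ep,S^{\ep'})^\nu\sigma^{\alpha}\omega_\sigma(x-y).\label{eq-step2}
\end{align}
\end{lemma}

\begin{proof}
By Taylor's formula, a $C^2$ function $\varphi$ on $[0,1]$ satisfies
\begin{equation}\label{eq-taylor}
|\varphi'(0)|\le2\theta^{-1}\sup|\varphi|+\theta\sup|\varphi''|,\qquad0<\theta\le1.
\end{equation}
Put $\varphi(\theta)=e^\ep_{s,t}(v+\theta z;x,y)$ and $\gamma=\kappa/(2d+2)$. By (A.1),
$\varphi,\varphi',\varphi''$ are bounded by $C\sigma^{\kappa-d/2}$. If
$|x-y|\le2\sigma^{1/2-\gamma}$, then $\omega_\sigma(x-y)\ge c\sigma^{\kappa/2-d/2}$, and
\eqref{eq-step1} follows.

Let $|x-y|>2\sigma^{1/2-\gamma}$ and $A=2+d/2$. The Gaussian decay of the heat kernel
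gives $p_{2\sigma}(x-y)\le C\sigma^A$, and $p_\sigma(\cdot-y)\le C\sigma^A$ on
$B(x,\sigma^{1/2-\gamma})$. Apply Lemma \ref{lem-local}, with exponent $A+d/2$, to
$g=(p_\sigma(\cdot-y)-C\sigma^A)^+$. As $\|p_\sigma(\cdot-y)-g\|\le C\sigma^A$, we get
$\sup|\varphi|\le C\sigma^A$. Now \eqref{eq-taylor} with $\theta=\sigma^{1+d/2}$ gives
$|\varphi'(0)|\le C\sigma$. Since $\sigma\le C\sigma^{1/2}\omega_\sigma$, this completes
the proof of \eqref{eq-step1}.

Write $\rho=\rho(S^\ep,S^{\ep'})\le2$. Inequality \eqref{eq-taylor}, applied to
$(S^\ep_{s,t}-S^{\ep'}_{s,t})(v+\theta z)$ with $\theta=\rho^{1/2}/2$, gives
$\|DS^\ep_{s,t}(v)-DS^{\ep'}_{s,t}(v)\|\le C\rho^{1/2}$. So the left side of
\eqref{eq-step2} is at most $C\rho^{1/2}\sigma^{-(d+1)/2}\omega_\sigma(x-y)$. It is also
at most $C\sigma^{\kappa/2}\omega_\sigma(x-y)$. The geometric mean of these bounds, with
weight $2\nu=\kappa/(2(\kappa+d+1))$ on the first, is \eqref{eq-step2}.
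\end{proof}

\begin{proposition}\label{prop-kernel}
Assume (A.1). There is $\tau_1\in(0,\tau_0]$ such that, for $0<\tau=t-s\le\tau_1$ and
$v\in B_R$, the operator $DS^\ep_{s,t}(v)$ has a nonnegative kernel
\[
J^\ep_{s,t}(v;x,y)=p_\tau(x-y)+q^\ep_{s,t}(v;x,y),
\]
continuous in $(s,t,v,x,y)$. Moreover, for $v,v'\in B_R$,
\begin{align}
|q^\ep_{s,t}(v;x,y)|&\le C\tau^\alpha\omega_\tau(x-y),\label{eq-q1}\\
|q^\ep_{s,t}(v;x,y)-q^\ep_{s,t}(v';x,y)|&\le C\|v-v'\|\,\tau^\alpha\omega_\tau(x-y),
\label{eq-q2}\\
|q^\ep_{s,t}(v;x,y)-q^{\ep'}_{s,t}(v;x,y)|
&\le C\rho(S^\ep,S^{\ep'})^\nu\,\tau^\alpha\omega_\tau(x-y).\label{eq-q3}
\end{align}
\end{proposition}

\begin{proof}
Fix $s_0$, a smooth $v\in B_R$ and a smooth $z$ with $\|z\|\le1$. Let
$I=[s_0,(s_0+\tau_1)\wedge T]$ and $u^\theta(r)=S^\ep_{s_0,r}(v+\theta z)$ for $r\in I$.
A dot denotes the derivative in $\theta$, and all estimates are made at $\theta=0$. By
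(A.1), $u^0(r)\in B_{R+1}$ and $\|\dot u(r)\|\le2$.

The operators $J_{s,t}=DS^\ep_{s,t}(u^\theta(s))$, $s<t$ in $I$, form the evolution
system of an equation \eqref{eq-lin} whose coefficients are smooth in $(\theta,r,x)$. We
identify them with their kernels, which are continuous and nonnegative. The classical
Gaussian bounds on $J$ and $\nabla J$, and the formula
$\dot J_{s,t}=\int_s^tJ_{r,t}(\dot b\cdot\nabla+\dot V)J_{s,r}\,dr$, show that
\[
\Theta:=\sup_{s<t\text{ in }I}\ \sup_{x,y}\
\frac{|J_{s,t}(x,y)|+|\dot J_{s,t}(x,y)|}{\omega_{t-s}(x-y)}<\infty.
\]
We have to bound $\Theta$ independently of $\ep$, $v$ and $z$.

Given $s<t$ in $I$, put $\tau=t-s$, $\sigma_j=2^{-j}\tau$, $t_j=s+\sigma_j$ and
$e_j=e^\ep_{t_j,t_{j-1}}(u^\theta(t_j))$. As $t_{j-1}-t_j=\sigma_j$,
\[
J_{t_j,t}P_{\sigma_j}-J_{t_{j-1},t}P_{\sigma_{j-1}}
=J_{t_{j-1},t}\,(J_{t_j,t_{j-1}}-P_{\sigma_j})P_{\sigma_j}=J_{t_{j-1},t}\,e_j.
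\]
The kernel of $J_{t_j,t}P_{\sigma_j}$ converges pointwise to that of $J_{s,t}$, and the
same is true of the derivatives in $\theta$. Consequently
\begin{equation}\label{eq-series}
J_{s,t}=p_\tau+e_1+\sum_{j\ge2}J_{t_{j-1},t}\,e_j,
\end{equation}
and the series may be differentiated term by term. Since
$t-t_{j-1}+\sigma_j\in[\tau/2,\tau]$, \eqref{eq-omega} gives
$\omega_{t-t_{j-1}}*\omega_{\sigma_j}\le C\omega_\tau$ for $j\ge2$. By \eqref{eq-step1},
\begin{equation}\label{eq-boot}
|J_{s,t}-p_\tau|+|\dot J_{s,t}|\le C(1+\Theta)\tau^\alpha\omega_\tau.
\end{equation}
Thus $\Theta\le C+C(1+\Theta)\tau_1^\alpha$, and $\Theta\le C$ once $\tau_1$ is small.
Taking $s=s_0$ in \eqref{eq-boot}, we obtain \eqref{eq-q1} and \eqref{eq-q2} for smooth
$v,v'$.

Let $J'$ and $e_j'$ be the corresponding objects for $\ep'$, with the same $s_0$ and $v$.
Put $\rho=\rho(S^\ep,S^{\ep'})$ and
$\Theta'=\sup|J_{s,t}-J'_{s,t}|/\omega_{t-s}<\infty$. The two trajectories differ by at
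most $\rho$, so Lemma \ref{lem-step} gives
$|e_j-e'_j|\le C\rho^\nu\sigma_j^\alpha\omega_{\sigma_j}$. Subtracting the two series
\eqref{eq-series}, we find
\[
|J_{s,t}-J'_{s,t}|\le C(\rho^\nu+\Theta')\tau^\alpha\omega_\tau.
\]
For small $\tau_1$ this implies $\Theta'\le C\rho^\nu$, and then \eqref{eq-q3}. Finally,
\eqref{eq-q2} and the density of smooth functions extend all the assertions to $B_R$.
\end{proof}

Under (A.2), estimate \eqref{eq-q3} shows that $q^\ep$ converges to a continuous kernel
$q^0$. We have $J^0:=p+q^0\ge0$, and \eqref{eq-q1}--\eqref{eq-q3} also hold for the index
$0$. Passing to the limit in the mean value formula gives
\begin{equation}\label{eq-mean}
S_{s,t}(v)-S_{s,t}(v')=\int_0^1J^0_{s,t}\bigl(v-\theta(v-v')\bigr)(v-v')\,d\theta,
\qquad v,v'\in B_R.
\end{equation}

\section{Uniform estimates for the penalised problem}\label{sec-pen}

For a continuous path $u$ in $B_R$, a measure $\eta$, $\ep\ge0$ and $t-s\le\tau_1$, put
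\[
H^\ep_{s,t}(u,\eta)=Q^\ep_{s,t}(u(s))
+\int_{[s,t)\times\T}q^\ep_{r,t}(u(r);\cdot,y)\,\eta(dr,dy).
\]
By (R.3), a solution of the $\ep$-th regular equation with force $h$ satisfies
\begin{equation}\label{eq-duhamel}
u(t)=P_{t-s}u(s)+G_{s,t}h+H^\ep_{s,t}(u,h),\qquad0\le t-s\le\tau_1,
\end{equation}
as long as it stays in $B_R$. If $\|\eta1_{[s,t]}\|_*\le M$, then Proposition
\ref{prop-kernel} and \eqref{eq-morrey1} give
\begin{align}
\|H^\ep_{s,t}(u,\eta)\|&\le C(1+M)(t-s)^\alpha,\label{eq-H1}\\
\|H^\ep_{s,t}(u,\eta)-H^\ep_{s,t}(u',\eta)\|
&\le C(1+M)(t-s)^\alpha\sup_{[s,t]}\|u-u'\|,\label{eq-H2}\\
\|H^\ep_{s,t}(u,\eta)-H^{\ep'}_{s,t}(u,\eta)\|&\le C(1+M)\rho(S^\ep,S^{\ep'})^\nu.
\label{eq-H3}
\end{align}

Let $\pi(u)=(u\vee\psi_-)\wedge\psi_+$. We denote by $u^{\ep,n}$ the solution of the
penalised equation
\begin{equation}\label{eq-pen}
\partial_tu=\Delta u+F^\ep(t,x,u,\nabla u)-n(u-\pi(u)),\qquad u(0)=u_0,
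\end{equation}
and by $h^{\ep,n}=-n(u^{\ep,n}-\pi(u^{\ep,n}))$ its force. We also put
\[
\mu(\sigma)=\max_\pm\sup_{0\le r-s\le\sigma}\|\psi_\pm(r)-P_{r-s}\psi_\pm(s)\|,
\]
which tends to zero with $\sigma$.

\begin{lemma}\label{lem-pen}
There are $M$, $n_0$ and numbers $a_n\in(0,\frac12]$ tending to zero, all independent of
$\ep$ and $u_0$, such that for $n\ge n_0$ the solution $u^{\ep,n}$ exists on $[0,T]$ and
\[
\|h^{\ep,n}\|_*\le M,\qquad\|u^{\ep,n}-\pi(u^{\ep,n})\|_T\le a_n.
\]
\end{lemma}

\begin{proof}
We omit the indices. Let $t_*$ be the first time at which $\|u\|=R$, or $T$ if there is
none. For $s<t_*$ write $u=w+z$, where
\[
w(t)=P_{t-s}u(s)+G_{s,t}h,\qquad z(t)=H^\ep_{s,t}(u,h).
\]
Then $(\partial_t-\Delta)w=h$, and $z$ is continuous with $z(s)=0$.

Choose $\delta>0$ and a smooth $\bar\psi$ with
$\psi_-+2\delta\le\bar\psi\le\psi_+-2\delta$. Given $\tau\le\tau_1$, let
$t_1\le(s+\tau)\wedge t_*$ be maximal such that $\|z\|\le\delta$ on $[s,t_1]$. On this
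interval, $h<0$ implies $u>\psi_+$ and hence $w-\bar\psi\ge\delta$. Similarly $h>0$
implies $w-\bar\psi\le-\delta$. As $|w|\le R+\delta$,
\[
(\partial_t-\Delta)(w-\bar\psi)^2
\le2(w-\bar\psi)\bigl(h-(\partial_t-\Delta)\bar\psi\bigr)\le-2\delta|h|+C.
\]
Integration against the heat kernel gives $2\delta\,G_{s,t}|h|\le C$ for $t\in[s,t_1]$.
By \eqref{eq-morrey2}, $\|h1_{[s,t_1]}\|_*\le M_0$, with $M_0$ independent of $\tau$. In
view of \eqref{eq-H1} we can fix $\tau$ so that this forces $\|z\|\le\delta/2$ on
$[s,t_1]$. Then $t_1=(s+\tau)\wedge t_*$. Summing over consecutive intervals,
\[
\|h1_{[0,t_*]}\|_*\le M:=M_0(1+T/\tau).
\]

Next let $\sigma=n^{-1/2}\le\tau_1$. Fix $t\in(0,t_*]$ and use the decomposition with
$s=(t-\sigma)^+$. The function $\tilde w(r)=w(r)-P_{r-s}\psi_+(s)$ solves
$(\partial_r-\Delta)\tilde w=h$, and on $[s,t]$
\[
|\tilde w-(u-\psi_+)|\le b_n:=C(1+M)\sigma^\alpha+\mu(\sigma).
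\]
Hence $h\le-n(\tilde w-b_n)$ wherever $\tilde w>b_n$. By (R.2) for the heat equation,
\[
\tilde w(t)\le b_n+e^{-n(t-s)}\|(u(s)-\psi_+(s))^+\|.
\]
The last term vanishes if $s=0$ and is at most $2Re^{-\sqrt n}$ otherwise. Thus
$u-\psi_+\le a_n:=2b_n+2Re^{-\sqrt n}$ on $[0,t_*]$, and by symmetry $\psi_--u\le a_n$.
For large $n$ we have $a_n\le\frac12$. Then $\|u\|$ does not reach $R$, and $t_*=T$.
\end{proof}

The next lemma compares equations with the same force.

\begin{lemma}\label{lem-stab}
Let $h$ be a force with $\|h\|_*\le M$. Suppose that $u\in C([0,T];B_{R-1})$ satisfies
\eqref{eq-duhamel} up to an error of norm at most $b$, for all $0\le t-s\le\tau_1$. Let
$\tilde u$ solve the $\ep$-th regular equation with force $h$ and $\tilde u(0)=u(0)$.
There is $C_M$ such that, if $C_Mb<1$, then $\tilde u$ exists on $[0,T]$ and
$\|\tilde u-u\|_T\le C_Mb$.
\end{lemma}

\begin{proof}
Choose $\tau_2=\tau_2(M)\le\tau_1$ such that the factor in \eqref{eq-H2} is at most
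$\frac14$ for $t-s\le\tau_2$. As long as $\tilde u$ stays in $B_R$, the difference
$w=\tilde u-u$ satisfies
\begin{equation}\label{eq-diff}
\|w(t)-P_{t-s}w(s)\|\le\tfrac14\sup_{[s,t]}\|w\|+b,\qquad0\le t-s\le\tau_2.
\end{equation}
So $\sup_{[s,t]}\|w\|\le\frac43(\|w(s)\|+b)$, and iteration gives $\|w\|\le C_Mb<1$. In
particular $\|\tilde u\|$ does not reach $R$.
\end{proof}

We have no Lipschitz estimate for $H^\ep$ as a function of $Gh$. To compare equations with
different forces we use their signs instead. Let $0<a\le1$. A solution $u$ on $[0,T]$ of a
regular equation with force $h$ will be called an \emph{$a$-solution} if
\begin{equation}\label{eq-asol}
\psi_--a\le u\le\psi_++a,\quad h\le0\text{ on }\{u>\psi_-+a\},\quad
h\ge0\text{ on }\{u<\psi_+-a\}.
\end{equation}
For example, $u^{\ep,n}$ is an $a_n$-solution. If $u$ or the walls are moved by at most
$a'$, then \eqref{eq-asol} remains true with $a+a'$ in place of $a$.

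\begin{proposition}\label{prop-comp}
Let $u,u'$ be $a$-solutions of the $\ep$-th regular equation with forces $h,h'$, and let
$\|h\|_*\le M$. Then
\[
\|u-u'\|_T\le C_M\bigl(a+\|u(0)-u'(0)\|\bigr).
\]
\end{proposition}

\begin{proof}
Fix $s$ and put $\lambda=3a+\|u(s)-u'(s)\|$. It is enough to prove that
$|u-u'|\le4R\lambda$ on $I=[s,(s+\tau_2)\wedge T]$ and to iterate. This is clear if
$\lambda\ge\frac12$, so let $\lambda<\frac12$.

Let $\bar u$ solve the equation with the force $h$ of $u$ and with
$\bar u(s)=u(s)+\lambda$. Inequality \eqref{eq-diff} holds for $w=\bar u-u$ with $b=0$.
It gives $\|w\|\le\frac43\lambda<1$, so $\bar u$ stays in $B_R$ on $I$. Since
$P_{t-s}\lambda=\lambda$, it also gives $|w-\lambda|\le\lambda/3$. Therefore
\[
u+2a\le\bar u\le u+\tfrac43\lambda\qquad\text{on }I\times\T.
\]
At a point where $u'>\bar u$ we have $u'>u+2a\ge\psi_-+a$, and so $h'\le0$. At the same
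point $u<u'-2a\le\psi_+-a$, and so $h\ge0$. By (R.2),
$u'\le\bar u\le u+\frac43\lambda$. Starting from $u(s)-\lambda$ we obtain in the same way
$u'\ge u-\frac43\lambda$.
\end{proof}

\section{The existence and the uniqueness of the reflected solution}\label{sec-main}

\begin{theorem}\label{thm-main}
Under assumptions (A.1)--(A.3), Problem \eqref{eq-main} has exactly one solution
$(u,\eta)$. It has the following properties.
\begin{enumerate}
\item[(a)] For $n\ge n_0$, $\|u^{\ep,n}-u\|_T\le C(a_n+\rho_\ep^\nu)$. Moreover
$h^{\ep,n}\to\eta$ weakly as $(\ep,n)\to(0,\infty)$.
\item[(b)] Let $u'$ correspond to a flow $S'$ and data $\psi'_\pm,u'_0$ which satisfy
(A.1)--(A.3) with the same $R,\kappa,N,\tau_0$. Then
\[
\|u-u'\|_T\le C\bigl(\|u_0-u_0'\|+\max_\pm\|\psi_\pm-\psi'_\pm\|_T+\rho(S,S')^\nu\bigr).
\]
\end{enumerate}
\end{theorem}

Definition \ref{def-sol} asks very little of $\eta$. For uniqueness we need to know that
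every solution has the structure found in Section \ref{sec-pen}.

\begin{lemma}\label{lem-any}
Every solution $(u,\eta)$ satisfies $\|\eta\|_*<\infty$ and, almost everywhere on $\T$,
\begin{equation}\label{eq-duhamel0}
u(t)=P_{t-s}u(s)+G_{s,t}\eta+H^0_{s,t}(u,\eta),\qquad0\le t-s\le\tau_1.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s<t$ with $t-s\le\tau_1$ and $\phi\in E$. Put
$\Psi(r,v)(y)=\int_\T\phi(x)J^0_{r,t}(v;x,y)\,dx$ for $r<t$, and $\Psi(t,v)=\phi$. By
\eqref{eq-q1} and \eqref{eq-q2}, $\Psi:[s,t]\times B_R\to E$ is bounded, continuous, and
Lipschitz in $v$. For a partition $(t_i)$ of $[s,t]$ let
$k_i=u(t_{i+1})-S_{t_i,t_{i+1}}(u(t_i))$. Then $\max_i\|k_i\|$ tends to zero with the
mesh. The flow property and \eqref{eq-mean} give
\[
\langle u(t)-S_{s,t}(u(s)),\phi\rangle
=\sum_i\int_0^1\bigl\langle k_i,\Psi(t_{i+1},u(t_{i+1})-\theta k_i)\bigr\rangle\,d\theta.
\]
By condition (iii), replacing $k_i$ by $G_{t_i,t_{i+1}}\eta$ in the first argument of the
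pairing changes the sum by $o(1)$. Moreover,
\[
\bigl\|P_{t_{i+1}-r}\Psi(t_{i+1},u(t_{i+1})-\theta k_i)-\Psi(r,u(r))\bigr\|\to0,
\]
uniformly in $i$, $\theta$ and $r\in[t_i,t_{i+1}]$. Hence
\begin{equation}\label{eq-tested}
\langle u(t)-S_{s,t}(u(s)),\phi\rangle
=\int_{[s,t]\times\T}\Psi(r,u(r))(y)\,\eta(dr,dy).
\end{equation}
By Fubini's theorem this is \eqref{eq-duhamel0}.

By Remark \ref{rem-def}, the supports of $\eta^+$ and $\eta^-$ are at a positive distance
from each other. In the rest of this proof the constants depend on that distance. Let
$\ell$ be small, and let $\Gamma=[s,t]\times B(x_0,\ell)\subset[0,T]\times\T$ be a
cylinder with $0<t-s\le\ell^2$ which meets the support of $\eta^+$. Take $0\le\phi\le1$
equal to one on $B(x_0,2\ell)$ and to zero outside $B(x_0,3\ell)$.

The left side of \eqref{eq-tested} is at most $C\ell^d$. The integrand on the right is
nonnegative, and on $\Gamma$ it is at least $P_{t-r}\phi-C\ell^{2\alpha}\ge c$. On the
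support of $\eta^-$ the distance $|y-x_0|$ is bounded below, so by \eqref{eq-q1} the
integrand is at most $C\ell^d$ there. It follows that
\[
c\,\eta^+(\Gamma)\le C\ell^d\bigl(1+\eta^-([0,T]\times\T)\bigr).
\]
The same argument applies to $\eta^-$. As $\eta$ is finite, $\|\eta\|_*<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\textbf{Step 1. Convergence.} Let $\rho=\rho(S^\ep,S^{\ep'})$ and $n,n'\ge n_0$. We claim
that
\begin{equation}\label{eq-cauchy}
\|u^{\ep,n}-u^{\ep',n'}\|_T\le C(a_n+a_{n'}+\rho^\nu).
\end{equation}
The left side is at most $2R$, so we may suppose that $\rho$ is small. By Lemma
\ref{lem-pen} and \eqref{eq-H3}, $u^{\ep,n}$ satisfies \eqref{eq-duhamel} for the index
$\ep'$ and the force $h^{\ep,n}$, up to an error $C\rho^\nu$. By Lemma \ref{lem-stab},
the $\ep'$-th equation with this force and initial value $u_0$ has a solution $\tilde u$
with $\|\tilde u-u^{\ep,n}\|_T\le C\rho^\nu$. It is an $(a_n+C\rho^\nu)$-solution.
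Comparing it with $u^{\ep',n'}$ by Proposition \ref{prop-comp} proves \eqref{eq-cauchy}.

Thus $u^{\ep,n}$ converges uniformly to a function $u$, at the rate stated in (a). By
Lemma \ref{lem-pen}, $u$ satisfies condition (i).

\medskip
\textbf{Step 2. Existence.} The total masses of $|h^{\ep,n}|$ are bounded by $CM$. Every
sequence $(\ep,n)\to(0,\infty)$ therefore has a subsequence along which
$(h^{\ep,n})^\pm$ converge weakly to measures $\eta^\pm$. By uniform convergence,
$\eta^+$ is carried by $\{u=\psi_-\}$ and $\eta^-$ by $\{u=\psi_+\}$. These sets are
disjoint. So $\eta=\eta^+-\eta^-$ satisfies (iv), and $|h^{\ep,n}|\to|\eta|$ weakly.

Pair \eqref{eq-duhamel} with $\phi\in E$, use \eqref{eq-q1} and pass to the limit. For
$t-s\le\tau_1$ we obtain
\begin{multline}\label{eq-L1}
\Bigl|\langle u(t)-S_{s,t}(u(s)),\phi\rangle
-\int_{[s,t]\times\T}P_{t-r}\phi(y)\,\eta(dr,dy)\Bigr|\\
\le C\|\phi\|\,(t-s)^\alpha\,|\eta|([s,t]\times\T),
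\end{multline}
provided that each of $s,t$ is either an endpoint of $[0,T]$ or not an atom of the time
marginal of $|\eta|$. Let such intervals shrink to an arbitrary $r_0\in[0,T]$. Then
\eqref{eq-L1} gives $\int_{\{r_0\}\times\T}\phi\,d\eta=0$ for all $\phi$, which proves
(ii). Hence \eqref{eq-L1} holds without the proviso. Taking the supremum over
$\|\phi\|\le1$ and summing over a partition, we obtain (iii).

\medskip
\textbf{Step 3. Uniqueness.} Now let $(u,\eta)$ be any solution. We shall approximate $u$
by $a$-solutions of the regular equations. Put $M'=\|\eta\|_*$, which is finite by Lemma
\ref{lem-any}.

Split the integral in $H^0_{s,t}(u,\eta)$ at $r=(t-\sigma)\vee s$. By \eqref{eq-morrey1}
the part near $t$ is at most $CM'\sigma^\alpha$. In the other part the integrand
$q^0_{r,t}(u(r);x,y)$ is bounded and uniformly continuous. Together with (ii), this shows
that $t\mapsto H^0_{s,t}(u,\eta)$ is continuous in $E$. By \eqref{eq-duhamel0}, the
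function $Y(t)=G_{0,t}\eta$ has a version in $C([0,T];E)$ with $Y(0)=0$. We extend it by
zero to negative times.

Let $\chi_\delta$ be a smooth probability density supported in
$[0,\delta]\times B(0,\delta)$, and let $h^\delta$ be the restriction of
$\chi_\delta*\eta$ to $[0,T]\times\T$. Then $\|h^\delta\|_*\le M'$ and
$G_{0,t}h^\delta=(\chi_\delta*Y)(t)$. Since $G_{s,t}=G_{0,t}-P_{t-s}G_{0,s}$,
\begin{equation}\label{eq-mol1}
\lim_{\delta\to0}\ \sup_{s\le t}\|G_{s,t}h^\delta-G_{s,t}\eta\|=0.
\end{equation}
If $I\subset[0,T]$ is an interval and $\phi$ is a function on $I\times\T$ with modulus
of continuity $m_\phi$, then
\[
\Bigl|\int_{I\times\T}\phi\,d(h^\delta-\eta)\Bigr|
\le m_\phi(2\delta)\,|\eta|([0,T]\times\T)
+2\sup|\phi|\,\sup_r|\eta|([r,r+\delta]\times\T).
\]
The last supremum tends to zero by (ii). We use the same splitting as above, and let
first $\delta\to0$ and then $\sigma\to0$. This gives
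\begin{equation}\label{eq-mol2}
\lim_{\delta\to0}\ \sup_{0\le t-s\le\tau_1}
\|H^0_{s,t}(u,h^\delta)-H^0_{s,t}(u,\eta)\|=0.
\end{equation}

By \eqref{eq-duhamel0}, \eqref{eq-mol1}, \eqref{eq-mol2} and \eqref{eq-H3}, the function
$u$ satisfies \eqref{eq-duhamel} with the force $h^\delta$, up to an error which vanishes
as $\ep,\delta\to0$. Let $\tilde u^{\ep,\delta}$ solve the $\ep$-th equation with force
$h^\delta$ and initial value $u_0$. By Lemma \ref{lem-stab}, $\tilde u^{\ep,\delta}\to u$
uniformly. The force $h^\delta$ is positive only within distance $2\delta$ of
$\{u=\psi_-\}$, and negative only within distance $2\delta$ of $\{u=\psi_+\}$. Hence
$\tilde u^{\ep,\delta}$ is an $a$-solution, where $a\to0$ as $\ep,\delta\to0$. By
Proposition \ref{prop-comp}, $\|\tilde u^{\ep,\delta}-u^{\ep,n}\|_T\to0$ as
$\ep,\delta\to0$ and $n\to\infty$. So $u$ is the function constructed in Step 1.

Suppose that $(u,\eta)$ and $(u,\eta')$ are both solutions. By (iii),
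$\sum_i\|G_{t_i,t_{i+1}}(\eta-\eta')\|_{L^1}\to0$. Pairing the $i$-th term with
$\phi(t_{i+1})$, where $\phi\in C([0,T];E)$, gives $\int\phi\,d(\eta-\eta')=0$. Thus
$\eta=\eta'$. In particular the weak limit in Step 2 does not depend on the subsequence,
and (a) is proved.

\medskip
\textbf{Step 4. Dependence on the data.} Suppose first that $S=S'$, and let
$a=\max_\pm\|\psi_\pm-\psi'_\pm\|_T$. We may assume that $a\le\frac12$. The penalised
solution for the data $\psi'_\pm,u'_0$ is an $(a+a_n')$-solution for the walls
$\psi_\pm$, where $a'_n\to0$. Apply Proposition \ref{prop-comp} and pass to the limit. To
change the flow while keeping the data $\psi_\pm,u_0$, observe that the proof of
\eqref{eq-cauchy} applies to any two regular equations satisfying (A.1). Combining the
two estimates gives (b).
\end{proof}

\begin{remark}\label{rem-obst}
The theorem also applies to a constant sequence of regular equations. So
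$u^\ep=\lim_nu^{\ep,n}$ exists and solves the obstacle problem for the $\ep$-th equation.
By (a), $\|u^\ep-u\|_T\le C\rho_\ep^\nu$.
\end{remark}

We end this section by showing that reflection preserves the H\"older exponent in (A.1).

\begin{proposition}\label{prop-holder}
If the walls are $2\kappa$-H\"older for the parabolic distance, then so is $u$ on
$[t_0,T]\times\T$, for every $t_0>0$.
\end{proposition}

\begin{proof}
Let $\sigma=t-s$ be small and $\lambda=a_n+N\sigma^\kappa+\mu(\sigma)$. By (A.1),
$\bar u(r)=S^\ep_{s,r}(u^{\ep,n}(s)+\lambda)\ge\psi_-(r)$ on $[s,t]$. Hence
$h^{\ep,n}\le0$ where $u^{\ep,n}>\bar u$, and $u^{\ep,n}\le\bar u$ by (R.2). With the
symmetric lower bound we obtain, in the limit,
\[
\|u(t)-P_\sigma u(t-\sigma)\|\le2N\sigma^\kappa+\mu(\sigma)\le C\sigma^\kappa.
\]
Fix a small $\sigma\le t_0$, put $\sigma_j=2^{-j}\sigma$ and write
\[
u(t)=P_\sigma u(t-\sigma)
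+\sum_{j\ge1}P_{\sigma_j}\bigl(u(t-\sigma_j)-P_{\sigma_j}u(t-2\sigma_j)\bigr).
\]
The $j$-th term is bounded by $C\sigma_j^\kappa$ and its gradient by
$C\sigma_j^{\kappa-1/2}$. This gives the regularity in space. The regularity in time then
follows from the preceding estimate.
\end{proof}

\section{Reflected singular SPDEs}\label{sec-sing}

We return to \eqref{eq-main}, with $\beta\in(-2,0)$. Consider the regularity structure
associated in \cite{Hai,BHZ} with the unreflected equation. It contains symbols $\Xi_i$
of degree $\beta$, and we put $\Xi_0=\mathbf1$. Given a spatially periodic admissible
model, the local flow $S_{s,t}(v)$ is defined as the reconstruction at time $t$ of the
solution of
\begin{equation}\label{eq-fix}
U=P_{\cdot-s}v+\mathcal N(U),\qquad
\mathcal N(U)=\mathcal P\Bigl(1_{(s,\infty)}\sum_{i=0}^m\hat f_i(U)\,\Xi_i\Bigr).
\end{equation}
Here $\mathcal P$ is the lift of convolution with the heat kernel and $\hat f$ is the
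lift of composition with $f$. Our only assumption is the following.

\begin{trivlist}
\item[\textbf{(M)}] The admissible models $Z^\ep$ converge on compact sets to a model
$Z$. For smooth $v$, the flow given by $Z^\ep$ solves a regular equation \eqref{eq-reg}
with $h=0$ and a nonlinearity $F^\ep$.
\end{trivlist}

The second requirement is automatic if $Z^\ep$ is the canonical lift of smooth noises
$\xi^\ep_i$, renormalised as in \cite{BHZ}. Indeed, by \cite[Theorem 5.7]{BCCH} the
reconstruction then solves the equation with
\[
F^\ep=f_0(u)+\sum_{i=1}^mf_i(u)\xi^\ep_i
+\sum_{\mathfrak t}c^\ep_{\mathfrak t}\,\Upsilon_{\mathfrak t}(u,\nabla u).
\]
The last sum runs over the finitely many trees of negative degree, the
$c^\ep_{\mathfrak t}$ are constants, and $\Upsilon_{\mathfrak t}$ is a polynomial in the
$f_i^{(k)}(u)$ and the derivatives of $u$. The total parabolic order $j$ of these
derivatives of $u$ is that of the polynomial decorations of $\mathfrak t$. Since
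$\beta+2>0$, a contributing tree has degree at least $\beta+j$. Hence $j\le1$, and
$F^\ep$ is affine in $\nabla u$.

\begin{lemma}\label{lem-verify}
Under (M), assumptions (A.1) and (A.2) hold for every $R$ and every positive
$\kappa<\min(\frac12,1+\frac\beta2)$, with $S$ the flow given by $Z$. The constants
$N,\tau_0$ depend on the equation only through bounds on the models and on finitely many
derivatives of the $f_i$. On bounded sets of models, $\rho$ is bounded by a constant times
the distance between the models.
\end{lemma}

\begin{proof}
Fix $\gamma\in(-\beta,2)$. Let $\mathcal D$ be the space $\mathcal D^{\gamma,0}$ of
\cite[Section 6]{Hai} on $(s,t]\times\T$, with singularity at time $s$ and with values in
the function-like sector containing $U$ and its powers. We use the following facts from
\cite{Hai}. Their constants depend only on the size of the model on a fixed compact set,
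and so are uniform in $s$.
\begin{itemize}
\item Multiplication is continuous on $\mathcal D$. Composition with a smooth function of
finitely many variables is bounded and Lipschitz on bounded sets (Propositions 6.12 and
6.13, where the singularity exponent $0$ is allowed).
\item Multiplication by $\Xi_i$ maps $\mathcal D$ into $\mathcal D^{\gamma+\beta,\beta}$.
As $\gamma+\beta>0$ and $\beta>-2$, the operator $\mathcal P1_{(s,\infty)}$ maps this
space into $\mathcal D$ with norm at most $C(t-s)^\kappa$ (Theorem 7.1 and Lemma 7.3).
\end{itemize}
The reconstruction of $U\in\mathcal D$ is its component along $\mathbf1$, whose supremum
is bounded by $\|U\|_{\mathcal D}$. The map $v\mapsto P_{\cdot-s}v$ is bounded from $E$ to
$\mathcal D$, because $\|\partial^kP_rv\|\le C_kr^{-|k|/2}\|v\|$, where $|k|$ is the
parabolic order.

For a smooth $f$ put $g(a,b)=\int_0^1(1-\theta)f''(a+\theta b)\,d\theta$. Then
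\[
\hat f(U+V)=\hat f(U)+\widehat{f'}(U)\,V+\hat g(U,V)\,V^2.
\]
So $\hat f$ is Fr\'echet differentiable on $\mathcal D$, and its derivative is
multiplication by $\widehat{f'}(U)$. By induction it is smooth, with derivatives bounded
on bounded sets. Hence $\|D^j\mathcal N\|\le C(t-s)^\kappa$, $0\le j\le3$, on each ball
of $\mathcal D$.

For $v\in B_{R+2}$ and small $t-s$, equation \eqref{eq-fix} is therefore solved by
contraction in a fixed ball. By the implicit function theorem, the first three
derivatives of $v\mapsto U$ are bounded. Since $Q_{s,t}(v)$ is the reconstruction of
$\mathcal N(U)$ at time $t$, the chain rule gives the bounds in (A.1). The flow of
$Z^\ep$ agrees with the classical flow for smooth $v$, and hence for all $v\in B_{R+2}$ by
density and (R.1). Finally, the fixed point is locally Lipschitz in the model, uniformly
in $v\in B_{R+2}$, by \cite[Theorem 7.8]{Hai}; the required estimate for $\hat f$ with
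two models is in \cite[Section 3]{HP}. This gives (A.2) and the last assertion.
\end{proof}

\begin{theorem}\label{thm-sing}
Let $d\ge1$, let $f_0,\dots,f_m$ be smooth, and assume (M) for some $\beta\in(-2,0)$.
For every $T>0$, all continuous walls $\psi_-<\psi_+$ and every $u_0\in K_0$, Problem
\eqref{eq-main} has exactly one solution $(u,\eta)$ on $[0,T]$.

The solutions $u^{\ep,n}$ of the renormalised penalised equations \eqref{eq-pen}
converge uniformly to $u$ as $(\ep,n)\to(0,\infty)$, and their penalties converge weakly
to $\eta$. The solutions $u^\ep$ of the renormalised obstacle problems also converge
uniformly to $u$. In the supremum norm, $u$ is locally Lipschitz in $(u_0,\psi_-,\psi_+)$
and locally H\"older in $Z$.

If the $f_i$ and all their derivatives are bounded, the same is true for a single wall,
that is, for $\psi_+\equiv+\infty$.
\end{theorem}

\begin{proof}
For two walls, combine Lemma \ref{lem-verify}, Theorem \ref{thm-main} and Remark
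\ref{rem-obst}.

For one wall, apply the bound in Lemma \ref{lem-verify} to the functions $f_i(c+\cdot)$,
$c\in\R$, with $v=0$. This gives $\tau>0$, independent of $c$, $\ep$ and $s$, such that
$\|S^\ep_{s,t}(c)-c\|\le1$ for $t-s\le\tau$. Put
\[
L_0=\max(\sup u_0,\sup\psi_-)+2(1+T/\tau),
\]
and introduce an upper wall $\psi_+\equiv L>L_0$. Given $s$, let
$c=1+\max(\sup u^{\ep,n}(s),\sup\psi_-)$. Then $S^\ep_{s,t}(c)\ge\psi_-(t)$ for
$t-s\le\tau$, and (R.2) gives $u^{\ep,n}(t)\le S^\ep_{s,t}(c)\le c+1$. By iteration,
$u^{\ep,n}\le L_0$. So the upper wall is never touched, and the limit solves the problem
with one wall. Conversely, any solution with one wall solves the problem with two walls
for all large $L$. The assertions follow from the first case.
\end{proof}

For random noises the models converge in probability. Passing to almost surely convergent
subsequences, we see that the solution exists almost surely and that the approximations in
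Theorem \ref{thm-sing} converge in probability. The exceptional set does not depend on
the initial value or on the walls. Convergence of the models is proved for general classes
of noises in \cite{CH,HS}. For spatial white noise on the two-dimensional torus it is
proved in \cite[Section 10]{Hai}, with
\[
F^\ep=f_0(u)+f_1(u)\xi^\ep-C_\ep f_1'(u)f_1(u)
\]
and logarithmically divergent constants $C_\ep$. Thus the generalised parabolic Anderson
model with reflection is globally well posed.

\medskip
We next take $d=m=1$, write $f=f_1$, and let $\xi=\partial_tW$, where $W$ is a cylindrical
Wiener process on $L^2(\T)$ with its usual augmented filtration. Let $\varrho$ be smooth,
compactly supported, even in $x$ and of integral one. Let $\xi^\ep$ be the convolution of
$\xi$ with $\ep^{-3}\varrho(\ep^{-2}t,\ep^{-1}x)$. Hairer and Pardoux \cite{HP} found
constants $c_0,c_1,c_2$, depending on $\varrho$, for which (M) holds in probability with
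\begin{equation}\label{eq-HP}
F^\ep=f_0+f\xi^\ep-\ep^{-1}c_0\,f'f-c_1(f')^3f-c_2f''f'f^2.
\end{equation}
By \cite[Theorem 1.1]{HP}, if $f_0'$ and $f'$ are bounded and $v\in E$, then
$S^\ep_{s,\cdot}(v)$ converges uniformly, in probability, to the It\^o solution of the
unreflected equation.

\begin{theorem}\label{thm-WZ}
In this setting, let the walls and $u_0$ be deterministic. The solution $(u,\eta)$ of
Theorem \ref{thm-sing} is the unique adapted pair which satisfies conditions (i), (ii)
and (iv) of Definition \ref{def-sol} and the It\^o equation
\begin{equation}\label{eq-ito}
u(t)=P_tu_0+\int_0^tP_{t-r}f_0(u(r))\,dr+\int_0^tP_{t-r}f(u(r))\,dW(r)+G_{0,t}\eta.
\end{equation}
Consequently, the solutions of the obstacle problems with nonlinearity \eqref{eq-HP}
converge uniformly, in probability, to the reflected It\^o solution. Moreover, outside a
single null set, the It\^o equation generates a flow of Lipschitz maps $K_s\to K_t$,
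$0\le s\le t\le T$.
\end{theorem}

For a single wall the coefficients are assumed to be as in Theorem \ref{thm-sing}, and the
maps are Lipschitz on bounded sets.

\begin{proof}
With two walls, changing $f_0$ and $f$ outside $[-R-3,R+3]$ does not affect the solution.
So we may assume in both cases that they are bounded together with their derivatives. On
$[0,t]$, the functions $u^{\ep,n}$ and $h^{\ep,n}$ depend on $W$ only up to time
$t+C\ep^2$. As the filtration is right continuous, $(u,\eta)$ is adapted.

Let $X^s$ be the unreflected It\^o solution with $X^s(s)=u(s)$. On the event
$\{t-s\le\tau_0\}$ we have $X^s(t)=S_{s,t}(u(s))$ almost surely. For a deterministic
initial value this is the result of \cite{HP} just quoted. It extends to
$\mathcal F_s$-measurable initial values with countable range, and then to $u(s)$, because
both sides are continuous in probability with respect to the initial value.

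Take a partition $(t_i)$ of $[0,t]$ and put $X=X^{t_i}$ on $[t_i,t_{i+1})$. On the event
that the mesh is at most $\tau_0$,
\begin{multline*}
u(t)-P_tu_0-G_{0,t}\eta-\int_0^tP_{t-r}f_0(X(r))\,dr-\int_0^tP_{t-r}f(X(r))\,dW(r)\\
=\sum_iP_{t-t_{i+1}}\bigl(u(t_{i+1})-S_{t_i,t_{i+1}}(u(t_i))-G_{t_i,t_{i+1}}\eta\bigr).
\end{multline*}
Let the mesh tend to zero. The right side tends to zero in $L^1(\T)$ by (iii). By the
bound on $Q^0$ and the continuity of $u$, $X\to u$ uniformly, almost surely. The It\^o
isometry and dominated convergence now give \eqref{eq-ito}.

Uniqueness for \eqref{eq-ito} follows by the argument of \cite{XZ}, which we recall. Let
$(u,\eta)$ and $(u',\eta')$ be two solutions, and let $z,z'$ be the continuous versions of
the sums of the first three terms in \eqref{eq-ito}. Then $(u-z,\eta)$ solves the
reflected problem for $F=0$ with walls $\psi_\pm-z$, and likewise for $(u'-z',\eta')$.
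When $F=0$, the proof of Proposition \ref{prop-comp} works on the whole time interval with
$\bar u=u+\lambda$ and without restriction on $a$. Hence
$\|u-u'\|_t\le4\|z-z'\|_t$. For large $p$ the standard estimate for stochastic
convolutions gives
$\mathbb E\|z-z'\|_t^p\le C\int_0^t\mathbb E\|u-u'\|_r^p\,dr$, and the left side is finite
because the coefficients are bounded. Gronwall's lemma yields $u=u'$, and then
$\eta=\eta'$.

Finally, for a fixed realisation of the model, Theorem \ref{thm-sing} applies to all
initial times and values at once. The flow property follows from its uniqueness assertion.
\end{proof}

\begin{remark}
The Cole--Hopf transformation extends the construction to the generalised KPZ equation
\[
\partial_tu=\Delta u+g(u)|\nabla u|^2+f_0(u)+\sum_{i=1}^mf_i(u)\xi_i+\eta
\]
between two smooth walls. Let $\Phi'=\exp\int g$. For smooth noise, $w=\Phi(u)$ solves
\eqref{eq-main} with coefficients $(\Phi'f_i)\circ\Phi^{-1}$, walls $\Phi(\psi_\pm)$ and
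reflection term $\Phi'(u)\eta$. By Theorem \ref{thm-sing}, the obstacle problems for $u$
converge when their counterterms are pulled back from those for $w$. For example,
$\Phi=\exp$ and \eqref{eq-HP} show that the solutions of
\[
\partial_tu=\partial_x^2u+(\partial_xu)^2+\xi^\ep-\ep^{-1}c_0-c_1+\eta
\]
between two such walls converge uniformly, in probability. The limit is the logarithm of
the reflected It\^o solution with $f_0=0$, $f(w)=w$ and walls $e^{\psi_\pm}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Aida} S.~Aida, Reflected rough differential equations,
\emph{Stochastic Process. Appl.} 125 (2015), 3570--3595.

\bibitem{Alek} V.~M.~Alekseev, An estimate for the perturbations of the solutions of
ordinary differential equations, \emph{Vestnik Moskov. Univ. Ser. I Mat. Meh.} (1961),
no.~2, 28--36.

\bibitem{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev and M.~Hairer, Renormalising SPDEs in
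regularity structures, \emph{J. Eur. Math. Soc.} 23 (2021), 869--947.

\bibitem{BHZ} Y.~Bruned, M.~Hairer and L.~Zambotti, Algebraic renormalisation of
regularity structures, \emph{Invent. Math.} 215 (2019), 1039--1156.

\bibitem{BZ} Z.~Brze\'zniak and T.~Zhang, Reflection of stochastic evolution equations in
infinite dimensional domains, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023),
1549--1571.

\bibitem{CH} A.~Chandra and M.~Hairer, An analytic BPHZ theorem for regularity
structures, arXiv:1612.08138.

\bibitem{Davie} A.~M.~Davie, Differential equations driven by rough paths: an approach
via discrete approximation, \emph{Appl. Math. Res. Express} (2008), abm009.

\bibitem{DGHT} A.~Deya, M.~Gubinelli, M.~Hofmanov\'a and S.~Tindel, One-dimensional
reflected rough differential equations, \emph{Stochastic Process. Appl.} 129 (2019),
3261--3281.

\bibitem{DP} C.~Donati-Martin and \'E.~Pardoux, White noise driven SPDEs with reflection,
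\emph{Probab. Theory Related Fields} 95 (1993), 1--24.

\bibitem{FO} T.~Funaki and S.~Olla, Fluctuations for $\nabla\phi$ interface model on a
wall, \emph{Stochastic Process. Appl.} 94 (2001), 1--27.

\bibitem{Gas} P.~Gassiat, Non-uniqueness for reflected rough differential equations,
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021), 1369--1387.

\bibitem{GIP} M.~Gubinelli, P.~Imkeller and N.~Perkowski, Paracontrolled distributions
and singular PDEs, \emph{Forum Math. Pi} 3 (2015), e6.

\bibitem{Hai} M.~Hairer, A theory of regularity structures, \emph{Invent. Math.} 198
(2014), 269--504.

\bibitem{HP} M.~Hairer and \'E.~Pardoux, A Wong--Zakai theorem for stochastic PDEs,
\emph{J. Math. Soc. Japan} 67 (2015), 1551--1604.

\bibitem{HS} M.~Hairer and R.~Steele, The BPHZ theorem for regularity structures via the
spectral gap inequality, \emph{Arch. Ration. Mech. Anal.} 248 (2024), Paper No.~9.

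\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva, \emph{Linear
and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LZZ} H.~Li, H.~Zhang and K.~Zhang, Reflected backward stochastic differential
equations with rough drivers, arXiv:2407.17898.

\bibitem{LLZ} Q.~Li, Y.~Li and T.~Zhang, Reflected stochastic partial differential
equations with fully local monotone coefficients in infinite dimensional domains,
arXiv:2603.04104.

\bibitem{NP} D.~Nualart and \'E.~Pardoux, White noise driven quasilinear SPDEs with
reflection, \emph{Probab. Theory Related Fields} 93 (1992), 77--89.

\bibitem{RTT} A.~Richard, E.~Tanr\'e and S.~Torres, Penalisation techniques for
one-dimensional reflected rough differential equations, \emph{Bernoulli} 26 (2020),
2949--2986.

\bibitem{Tan} H.~Tanaka, Stochastic differential equations with reflecting boundary
condition in convex regions, \emph{Hiroshima Math. J.} 9 (1979), 163--177.

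\bibitem{XZ} T.~Xu and T.~Zhang, White noise driven SPDEs with reflection: existence,
uniqueness and large deviation principles, \emph{Stochastic Process. Appl.} 119 (2009),
3453--3470.

\bibitem{ZY} T.~Zhang and J.~Yang, White noise driven SPDEs with two reflecting walls,
\emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 14 (2011), 647--659.

\end{thebibliography}
\end{document}
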